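\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\pr{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Eb{{\bf E}}
\def\F{{\mathcal F}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}

\begin{document}
\title{Series Jackson networks and entropy solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider long series Jackson networks whose service rates depend on the queue length, not necessarily
monotonically. If the stationary mean queue length is a convex function of the throughput, we prove that the rescaled
departure counts converge at all times to a Hopf--Lax formula, for arbitrary inputs and initial states, and that the
queue lengths are locally of product form. This gives the hydrodynamic limit of totally asymmetric zero-range
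processes beyond the formation of shocks, without attractiveness and without added viscosity. It covers all
nonincreasing rates with a positive limit, and confirms the supercritical hydrodynamics predicted by Sch\"utz and
Harris for the totally asymmetric condensing process.
\end{abstract}
\maketitle

\section{Introduction}
An initially empty exponential server of rate one turns an arrival process $D_0$ into the departure process
\[
D_1(t)=\inf_{0\le s\le t}\,[D_0(s)+S(t)-S(s)],
\]
where $S$ is the Poisson process of potential services. Iterating this identity along a line of such servers leads to
a law of large numbers. If $D_0(N\tau)/N\to A(\tau)$, then
\begin{equation}\label{eq:intro}
\frac1N D_{\lceil Nx\rceil}(N\tau)\longrightarrow \inf_{0\le s\le\tau}\,[A(s)+\Gamma(\tau-s,x)],
\end{equation}
with $\Gamma(\tau,x)=(\sqrt\tau-\sqrt x)_+^2$; see \cite{rost,glynnwhitt,srinivasan,seppalainen}.

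This paper proves (\ref{eq:intro}), and its analog for nonempty initial states, for the more general stations of
Jackson~\cite{jackson}, which serve at a rate $g(k)$ when $k$ customers are present. Only $\Gamma$ changes. It becomes
\begin{equation}\label{eq:Gamma}
\Gamma(\tau,x)=\sup_{0\le\lambda<1}\,[\lambda\tau-m(\lambda)x],
\end{equation}
where $m(\lambda)$ is the stationary mean queue length at throughput $\lambda$ and time is measured so that
$g(k)\to1$. We require that $m$ be convex, but not that $g$ be increasing. The main statements are
Theorems~\ref{thm:main} and~\ref{thm:product}.

For rates that do not depend on the queue length, the transient behavior is known in great detail. Dieker and
Warren~\cite{diekerwarren} write the transition probabilities as sums of non-crossing probabilities and deduce the
relaxation time. For general $g$ the product form of the stationary law survives, but their determinants and the
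pathwise identity above do not. The network is then a totally asymmetric zero-range process, and (\ref{eq:intro}) is
the Hopf--Lax formula for the entropy solution of
\begin{equation}\label{eq:pde}
\partial_\tau\rho+\partial_xJ(\rho)=0,\qquad J=m^{-1}.
\end{equation}

Solutions of (\ref{eq:pde}) develop shocks, and this limits the available methods. Rezakhanlou~\cite{rezakhanlou}
derives the entropy solution for attractive systems, which here means that $g$ is nondecreasing. The relative entropy
method of Yau~\cite{yau} needs no monotonicity but stops at the first shock. The compensated compactness method of
Fritz~\cite{fritz} and Fritz and T\'oth~\cite{fritztoth} passes through shocks, after adding to the dynamics a
symmetric part whose strength diverges with $N$. We know of no earlier derivation of (\ref{eq:pde}) beyond shocks for
a zero-range process with fixed non-monotone rates.

The best known non-monotone examples are servers that slow down under congestion, such as $g(k)=1+\gamma/k$. For
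$\gamma>2$ there is a critical density above which the excess customers condense \cite{evans,gss}. Sch\"utz and
Harris~\cite{schutzharris} argued, with support from simulations, that (\ref{eq:pde}) remains valid there with $J$
held at its critical value. This is known for attractive systems in which condensation is caused by
disorder~\cite{bmrs}. Our results include the non-attractive case, since $m$ is convex for every nonincreasing $g$.

Our proof follows the conditional law of each queue given its own past departures. The equations for this law are
classical~\cite{bremaud}, as is the idea that a queue increases the entropy of a customer stream~\cite{prabhakargallager}.
They yield one entropy inequality, the one that governs large deviations in \cite{varadhan}. For a convex flux one
entropy suffices to select the solution, by a theorem of Panov~\cite{panov}. From the proof of that theorem by De
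Lellis, Otto and Westdickenberg~\cite{dow} we borrow the idea of testing the inequality against a function of the
distance between the integrated solution and a barrier. The new point is that this can be done in the network itself,
because the entropy balance of a station tolerates random weights depending on the departure counts. We therefore
need no coupling and no two-block estimate.

\subsection*{Convergence to stationarity}
The relaxation time in \cite{diekerwarren} describes a fixed network as $t\to\infty$. Our results describe how a long
network reaches equilibrium. A line of $N$ empty stations with Poisson input of rate $\nu$ acquires its stationary
content at time $Nm'(\nu)+o(N)$. An overfull line is cleared by a shock, whose speed we also determine.

\subsection*{The model}
Customers enter at station $1$ and move from station $j$ to station $j+1$. There is no feedback, so we may take
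infinitely many stations. We assume that
\[
g(0)=0,\qquad g(k)>0\ \text{ for }k\ge1,\qquad \lim_{k\to\infty}g(k)=1,
\]
and put $g^*=\sup g$. Each station has an independent unit Poisson process of marks $(t,y)$ in
$[0,\infty)\times[0,g^*]$, and station $j$ completes a service at such a mark if $y\le g(Q_j(t-))$. Here $Q_j$ is its
queue length. Let $D_0(t)$ count the external arrivals in $(0,t]$, and set
\[
D_j(t)=D_0(t)-Q_1(t)-\dots-Q_j(t).
\]
Thus $D_j(t)-D_j(0)$ is the number of departures from station $j$.

With $w(k)=1/(g(1)\cdots g(k))$ and $Z(\lambda)=\sum_kw(k)\lambda^k$, the stationary law of a station fed at rate
$\lambda$ is $\pi_\lambda(k)=w(k)\lambda^k/Z(\lambda)$. Its mean is $m(\lambda)$. Let $\rho_c=m(1-)$, and let
$\Lambda$ be $[0,1]$ if $\rho_c<\infty$ and $[0,1)$ otherwise. We put $J=m^{-1}$ on $[0,\rho_c)$ and $J=1$ on
$[\rho_c,\infty)$. Our structural hypothesis is
\begin{equation}\label{eq:convex}
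m\text{ is convex on }[0,1),
\end{equation}
or equivalently that $J$ is concave.

The arrivals and the initial state depend on a parameter $N$. We suppose that
\begin{equation}\label{eq:data}
\frac1ND_0(N\tau)\to A(\tau),\qquad \frac1N\sum_{j\le Nx}Q_j(0)\to M(x)
\end{equation}
at all positive continuity points of two finite nondecreasing functions $A$ and $M$. We take $A$ left-continuous with
$A(0)=0$, and $M$ right-continuous. Batch arrivals, overload and macroscopic initial queues are all permitted. In the
proofs the data are deterministic. Random data that are independent of the marks and satisfy (\ref{eq:data}) in
probability are covered by conditioning along almost surely convergent subsequences.

\subsection*{Organization and notation}
Section~\ref{sec:balance} derives the entropy balance of one station, and Section~\ref{sec:local} uses it to obtain
local equilibrium. The main theorems are proved in Section~\ref{sec:main}. Section~\ref{sec:relaxation} treats the
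approach to stationarity and Section~\ref{sec:general} other geometries. Appendix~A collects the facts about $m$.

We write $\ell(y|u)=y\log(y/u)-y+u$ and $\ell(y)=\ell(y|1)$, with $0\log0=0$. Note that
$\ell(y|u)\ge(\sqrt y-\sqrt u)^2$. Constants $c,C>0$ do not depend on $N$.

\section{The entropy balance of a station}\label{sec:balance}
In this section $N$ is fixed. Only finitely many customers can visit the first $j$ stations before a given time, so
all sums are finite. Let $\F_j=\F_j(t)$ be generated by $D_j$ on $[0,t]$, and define
\[
p_j(k)=\pr(Q_j(t)=k\,|\,\F_j),\qquad \lambda_j=\sum_kg(k)p_j(k)\in[0,g^*].
\]
The argument $t$ is suppressed. The history of the stations after $j$ is a function of $D_j$ and of their own marks.
Consequently,
\begin{equation}\label{eq:ci}
\text{adding that history up to time $t$ to $\F_j$ does not change $p_j$.}
\end{equation}

We use the random variables
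\[
\sigma_j=\log\frac{p_j(Q_j)}{w(Q_j)},\qquad I_j=g(Q_j)\log\lambda_j-\lambda_j+1,
\]
\[
u_j=\frac{g(Q_j+1)\,p_j(Q_j+1)}{p_j(Q_j)},\qquad z_j=g(Q_j)1_{\{p_j(Q_j-1)=0\}}.
\]
The first two play the roles of entropy density and entropy flux. Directly from the definitions,
\begin{equation}\label{eq:means}
\E[u_j+z_j|\F_j]=\lambda_j,\qquad \E[I_j|\F_j]=\ell(\lambda_j),\qquad I_j\le\ell(g(Q_j)).
\end{equation}

\begin{proposition}\label{prop:balance}
Let $j\ge2$, and let $\chi(t,y)\ge0$ be continuously differentiable in $t$ for each integer $y$. Write $\chi$,
$\dot\chi$ and $\chi^+$ for $\chi(t,y)$, $\partial_t\chi(t,y)$ and $\chi(t,y+1)$ at $y=D_{j-1}(t)$. Then
$\E[\chi\sigma_j]$ is absolutely continuous in $t$, and
\begin{align*}
\frac{d}{dt}\E[\chi\sigma_j]={}&\E\big[\chi\,\ell(\lambda_{j-1})-\chi I_j\big]
+\E\big[\dot\chi\sigma_j+(\chi^+-\chi)\lambda_{j-1}(\sigma_j+\log\lambda_{j-1})\big]\\
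&-\E\big[\chi^+\ell(\lambda_{j-1}|u_j)+\chi z_j\big].
\end{align*}
\end{proposition}
\proof
Abbreviate $p_k=p_j(k)$, $f_k=p_k/w(k)$, $\lambda=\lambda_j$ and $\chi_k=\chi(t,D_j+k)$. Let
$\alpha_k=\E[g(Q_{j-1})1_{\{Q_j=k\}}|\F_j]$, so that $0\le\alpha_k\le g^*p_k$ and $\alpha_{-1}=0$. The vector
$(Q_1,\dots,Q_j)$ is a finite Markov chain, apart from the deterministic jumps of $Q_1$. Bayes' formula gives the usual
filtering equations \cite[Ch.~IV]{bremaud}. The process $D_j$ has $\F_j$-intensity $\lambda$. Between its jumps,
\[
\dot p_k=\alpha_{k-1}-\alpha_k-(g(k)-\lambda)p_k.
\]
At a jump, $p_k$ is replaced by $g(k+1)p_{k+1}/\lambda$, so that $(\chi_k,f_k)$ is replaced by
$(\chi_{k+1},f_{k+1}/\lambda)$.

We have $\E[\chi\sigma_j]=\E\Phi$ for $\Phi=\sum_k\chi_kp_k\log f_k$. Each $p_k$ is piecewise analytic, so $\Phi$ is
absolutely continuous between jumps of $D_j$. Its derivative plus $\lambda$ times its jump equals
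\begin{multline*}
\sum_k\dot\chi_kp_k\log f_k+\sum_k\alpha_k\big[\chi_{k+1}(1+\log f_{k+1})-\chi_k(1+\log f_k)\big]\\
-\sum_k\chi_kp_k\big[g(k)\log\lambda+g(k)-\lambda\big].
\end{multline*}
On a bounded time interval $\Phi$ is bounded. So are all the terms here except $\alpha_k\chi_{k+1}\log f_{k+1}$, which
is bounded above. We may therefore integrate in time and take expectations.

By (\ref{eq:ci}) for station $j-1$, the factor $g(Q_{j-1})$ in $\alpha_k$ can be replaced by $\lambda_{j-1}$ in the
expectation. Since $f_{k+1}/f_k=u_j$ on $\{Q_j=k\}$, the derivative of $\E[\chi\sigma_j]$ is
\[
\E\big[\dot\chi\sigma_j+(\chi^+-\chi)\lambda_{j-1}(1+\sigma_j)+\chi^+\lambda_{j-1}\log u_j-\chi(I_j-1+g(Q_j))\big].
\]
It remains to insert the identities $y\log u=y\log y-y+u-\ell(y|u)$ and $\E[\chi^+u_j]=\E[\chi(g(Q_j)-z_j)]$. The
second one is a shift of the summation index.
\endproof

\medskip
The next lemma says that $\sigma_j$ grows more slowly than $Q_j$. This is what allows us to include condensation.

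\begin{lemma}\label{lem:moments}
There is a function $\omega(k)=o(k)$ such that $|\sigma_j|\le\xi_j+\omega(Q_j)$, where $\xi_j\ge0$ and
$\pr(\xi_j>y)\le2e^{-y}$. Moreover, $\E I_j^2\le C$.
\end{lemma}
\proof
Take $\omega(k)=2\log(1+k)+|\log w(k)|$, which is $o(k)$ because $g(k)\to1$. Let $\xi_j$ be the positive part of
$-\log[(1+Q_j)^2p_j(Q_j)]$. Given $\F_j$, the probability that $\xi_j>y$ is at most $\sum_ke^{-y}(1+k)^{-2}$. For the
last claim, note that $\E[g(Q_j)^2\log^2\lambda_j]\le g^*\E[\lambda_j\log^2\lambda_j]$.
\endproof

\section{Local equilibrium}\label{sec:local}
Fix a positive integer $T$ and let $n=NT$. We observe the network at a random place and time. Let $(\tau,x)$ be uniform
on $(0,T)^2$ and independent of the network, and put $t=N\tau$ and $j=\lceil Nx\rceil+1$. Expectations that include
this choice are denoted by $\Eb$. By (\ref{eq:data}), for all times up to $n$,
\begin{equation}\label{eq:mass}
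\sum_{i\le n+1}Q_i\le CN,\qquad \max_{i\le n+1}|D_i|\le CN,\qquad \sum_{i\le n+1}\E|\sigma_i|\le CN.
\end{equation}
In particular $\Eb Q_j\le C$. Hence the vectors
\[
\Xi_N=(\tau,\,x,\,D_j/N,\,\lambda_{j-1},\,\lambda_j,\,p_j,\,Q_j)
\]
are tight, where $p_j$ lies in $[0,1]^{\Z_+}$ with the product topology.

\begin{proposition}\label{prop:local}
Every subsequential limit of $\Xi_N$ has the form $(\tau,x,H,\lambda,\lambda,\pi_\lambda,Q)$. Here $\lambda\in\Lambda$
almost surely, $\Eb Q<\infty$, and $Q$ has law $\pi_\lambda$ given $(\tau,x,H,\lambda)$.
\end{proposition}
\proof
Take $\chi=1$ in Proposition~\ref{prop:balance}, sum over $2\le j\le n+1$ and integrate over $[0,n]$. The flux terms
telescope by (\ref{eq:means}). With (\ref{eq:mass}) we get
\[
\Eb\big[\ell(\lambda_{j-1}|u_j)+z_j\big]\le C/N.
\]
Since $\Eb u_j\le g^*$, the Cauchy--Schwarz inequality gives $\Eb|u_j-\lambda_{j-1}|\le CN^{-1/2}$. Next, by
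(\ref{eq:means}),
\[
\Eb(\lambda_{j-1}-\lambda_j)^2=\Eb\big[\lambda_{j-1}^2-\lambda_j^2\big]
+2\,\Eb\big[\lambda_j(u_j+z_j-\lambda_{j-1})\big].
\]
The first term on the right telescopes, so the left side is at most $CN^{-1/2}$. It follows that
\[
\Eb\sum_k\big|g(k+1)p_j(k+1)-\lambda_jp_j(k)\big|=\Eb\big[|u_j-\lambda_j|+z_j\big]\le CN^{-1/4}.
\]

In a limit, therefore, the two intensities have a common value $\lambda$, and the limit $p$ of $p_j$ satisfies
$p(k)=p(0)w(k)\lambda^k$. The relation $\pr(Q_j=k|\F_j)=p_j(k)$ passes to the limit against bounded continuous
functions of $(\tau,x,D_j/N,\lambda_j,p_j)$. As $Q$ is finite, $p$ is a probability distribution, so $p=\pi_\lambda$.
Finally, $\Eb m(\lambda)=\Eb Q\le C$ by Fatou's lemma, whence $\lambda\in\Lambda$.
\endproof

\section{The cumulative number of departures}\label{sec:main}
The function $\Gamma$ of (\ref{eq:Gamma}) is continuous, subadditive and homogeneous of degree one on $[0,\infty)^2$.
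It satisfies $\Gamma(\tau,0)=\tau$ and $\Gamma(0,x)=0$. Define
\begin{equation}\label{eq:h}
h(\tau,x)=\min\Big\{\inf_{0\le y\le x}[-M(y)+\Gamma(\tau,x-y)],\ \inf_{0\le s\le\tau}[A(s)+\Gamma(\tau-s,x)]\Big\}.
\end{equation}
Both infima are attained, by lower semicontinuity. Subadditivity gives
\begin{equation}\label{eq:sub}
h(q+v)\le h(q)+\Gamma(v),\qquad q,v\in[0,\infty)^2.
\end{equation}
The function $h$ is nonincreasing in $x$, and nondecreasing and $1$-Lipschitz in $\tau$. It satisfies
$h(0,x)=-M(x)$, and it is continuous if $M$ is.

Our aim is to show that $H=h(\tau,x)$ in every limit of Proposition~\ref{prop:local}. We bound the conditional mean of
$H$ from above, and then $H$ itself from below.

\begin{lemma}\label{lem:upper}
The function $\bar h(\tau,x)=\Eb[H|\tau,x]$ satisfies $\bar h\le h$ almost everywhere. In the sense of distributions,
\begin{equation}\label{eq:grad}
\partial_\tau\bar h=\Eb[\lambda|\tau,x],\qquad -\partial_x\bar h\ge\Eb[m(\lambda)|\tau,x].
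\end{equation}
\end{lemma}
\proof
Let $\varphi\ge0$ be smooth with compact support in $(0,T)^2$. Since $\frac d{dt}\E D_j=\E\lambda_j$ and
$D_{j-1}-D_j=Q_j$,
\[
-\Eb[\varphi_\tau D_j/N]=\Eb[\varphi\lambda_j],\qquad \Eb[\varphi_xD_j/N]=\Eb[\varphi Q_j]+O(1/N).
\]
Proposition~\ref{prop:local} and Fatou's lemma give (\ref{eq:grad}). Hence $v\cdot\nabla\bar h\le\Gamma(v)$ for all
$v\in[0,\infty)^2$.

The functions $\E D_j(N\tau)/N$ are nonincreasing in $x$ and $g^*$-Lipschitz in $\tau$. So $\bar h$ has a version on
$[0,T)^2$ that is right-continuous in $x$ and Lipschitz in $\tau$. By (\ref{eq:data}), it satisfies
$\bar h(0,y)=-M(y)$ and $\bar h(s,0)\le A(s)$. Mollifying with kernels supported in the positive quadrant shows that
$\bar h(q+v)\le\bar h(q)+\Gamma(v)$ whenever $q$ and $q+v$ lie in $[0,T)^2$. Now take $q$ on the axes.
\endproof

\medskip
The lower bound is a comparison with smooth barriers. Write $x_j=(j-1)/N$.

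\begin{lemma}\label{lem:barrier}
For $\delta\in(0,1)$ there is a smooth function $\phi$ on $[0,T]^2$ with the following properties.
\begin{enumerate}
\item[(i)] $-\phi_x>0$ and $\phi_\tau<J(-\phi_x)$.
\item[(ii)] For large $N$, the inequality $\phi(t/N,x_j)\le D_j(t)/N-\delta/2$ holds on the sides $t=0$, $t=n$ and
$j=n+1$ of the rectangle $[0,n]\times\{1,\dots,n+1\}$. With probability tending to one it also holds on the side $j=1$.
\item[(iii)] As $\delta\to0$, $\phi\to h$ almost everywhere.
\end{enumerate}
\end{lemma}
\proof
Let $\phi^0(q)=\int h(q+v)\zeta(v)\,dv$, where $\zeta$ is a smooth probability density supported in
$[\delta/2,\delta]^2$. Let $\kappa$ be smooth and nondecreasing, with $\kappa=0$ on $[0,T-\delta]$ and
$\kappa(T)=T+M(T+1)+2$. Put
\[
\phi=\phi^0-\delta(2+\tau+x)-\kappa(\tau)-\kappa(x).
\]
Then (iii) holds. By (\ref{eq:convex}), the set $\mathcal C=\{(\lambda,\rho):\rho\ge0,\ \lambda\le J(\rho)\}$ is
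closed and convex. The supremum of $v_1\lambda-v_2\rho$ over $\mathcal C$ is $\Gamma(v)$ for $v\in[0,\infty)^2$ and is
infinite otherwise. Thus (\ref{eq:sub}) implies $(\phi^0_\tau,-\phi^0_x)\in\mathcal C$, and (i) follows.

We turn to (ii). On the sides $\tau=T$ and $x=T$ we have $\phi\le-M(T+1)-1$, whereas $D_j/N\ge-M(T+1)-o(1)$
throughout the rectangle. For the other two sides we use
\[
\phi(\tau,x)\le h(\tau,x+\delta/2)-\delta.
\]
This settles $t=0$, because $D_j(0)/N\ge-M(x_j+\delta/2)-o(1)$ uniformly in $j$.

For $j=1$, fix $\eta>0$ and choose $K$ with $g(k)\ge1-\eta$ for $k>K$. The martingale
$D_1-D_1(0)-\int g(Q_1)$ is $o(N)$ in probability, uniformly on $[0,n]$. Considering the last time before $t$ at which
$Q_1\le K$, if there is one, we obtain
\[
D_1(t)\ge\min\Big\{D_1(0)+t,\ \inf_{s\le t}[D_0(s-)+t-s]\Big\}-K-\eta n-o(N).
\]
By (\ref{eq:data}) the minimum is at least $Nh(t/N,0)-o(N)$, uniformly in $t$. Take $\eta<\delta/(4T)$.
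\endproof

\medskip
The equilibrium mean of $\sigma_j$ is
\[
s(\lambda)=\sum_k\pi_\lambda(k)\log\frac{\pi_\lambda(k)}{w(k)}=m(\lambda)\log\lambda-\log Z(\lambda).
\]
It satisfies $s'=m'\log\lambda$, while $\ell'=\log\lambda$. The following lemma is the second place where convexity
enters.

\begin{lemma}\label{lem:multiplier}
If $\phi$ is as in Lemma~\ref{lem:barrier}, there are smooth functions $a$ and $b<0$ on $[0,T]^2$ such that
\begin{equation}\label{eq:mult}
(\phi_\tau-\lambda)\big(s(\lambda)+a\big)+\big(m(\lambda)+\phi_x\big)\big(\ell(\lambda)+b\big)\le-c
\qquad\text{for all }\lambda\in\Lambda.
\end{equation}
\end{lemma}
\proof
Fix a point and write $(\bar\lambda,\bar\rho)=(\phi_\tau,-\phi_x)$. Choose $\lambda_0>0$ with
$\bar\lambda<\lambda_0<J(\bar\rho)$. Then $m_0=m(\lambda_0)<\bar\rho$ and $\theta=\log\lambda_0<0$. Consider the
nonnegative functions
\[
S(\lambda)=\int_{\lambda_0}^\lambda\log(y/\lambda_0)\,m'(y)\,dy,\qquad
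L(\lambda)=\int_{\lambda_0}^\lambda\log(y/\lambda_0)\,dy.
\]
Both $\log y$ and $m'(y)$ are increasing, so Chebyshev's integral inequality gives
$(m-m_0)L\le(\lambda-\lambda_0)S$. Therefore
\begin{equation}\label{eq:cheb}
(\bar\lambda-\lambda)S+(m-\bar\rho)L\le-(\lambda_0-\bar\lambda)S.
\end{equation}
We can write $S=s+a_0-\theta(m-\bar\rho)$ and $L=\ell+b_0-\theta(\lambda-\bar\lambda)$, where $a_0$ is a constant and
\[
b_0=-\ell(\lambda_0)+\theta(\lambda_0-\bar\lambda)<0.
\]
The terms containing $\theta$ cancel in (\ref{eq:cheb}), whose left side is thus
$(\bar\lambda-\lambda)(s+a_0)+(m-\bar\rho)(\ell+b_0)$.

Near $\lambda_0$ the function $S$ is comparable to $(\lambda-\lambda_0)^2$. Away from $\lambda_0$ it is comparable to
$1+m$. Hence $m-m_0-m'(\lambda_0)(\lambda-\lambda_0)\le CS$, and so
\[
m'(\lambda_0)(\bar\lambda-\lambda)+(m-\bar\rho)\le CS-(\bar\rho-m_0).
\]
Add $\varepsilon$ times this inequality to (\ref{eq:cheb}). For small $\varepsilon>0$, the constants
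$a=a_0+\varepsilon m'(\lambda_0)$ and $b=b_0+\varepsilon<0$ make the left side of (\ref{eq:mult}) at most $-c(1+m)$.
Since $|s|\le C(1+m)$, the same constants work in a neighborhood of the chosen point. Inequality (\ref{eq:mult}) is
affine in $(a,b)$, so a partition of unity completes the proof.
\endproof

\begin{theorem}\label{thm:main}
Assume (\ref{eq:convex}) and (\ref{eq:data}). At every continuity point $(\tau,x)\in(0,\infty)^2$ of $h$,
\[
\frac1ND_{\lceil Nx\rceil}(N\tau)\longrightarrow h(\tau,x)\qquad\text{in probability.}
\]
\end{theorem}
\proof
Pass to a subsequence along which $\Xi_N$ converges. Fix $\delta$, and take $\phi$, $a$ and $b$ from the last two
lemmas. We show that $H\ge\phi(\tau,x)$ almost surely. For $\beta>0$, introduce the weights
\[
W_j=\exp\big(\beta\phi(t/N,x_j)-\beta D_j(t)/N\big).
\]
They are bounded for fixed $\beta$, by (\ref{eq:mass}). Below, $C_\beta$ and the error terms may depend on $\beta$,
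but $c$ and $C$ do not. Smooth functions are evaluated at $(t/N,x_j)$, and we write $b_j$ when the index matters.

Apply Proposition~\ref{prop:balance} with $\chi=W_{j-1}$ and discard its last term, which is nonpositive. Here
$\dot\chi=\beta\phi_\tau\chi/N+O(N^{-2})$ and $\chi^+-\chi=-\beta\chi/N+O(N^{-2})$. Since $W_j$ is $\F_j$-measurable,
(\ref{eq:means}) gives
\[
-\E[W_{j-1}I_j]=-\E[W_j\ell(\lambda_j)]+\E[(W_j-W_{j-1})I_j].
\]
To the resulting inequality we add the two identities
\begin{align*}
\frac d{dt}\E[aW_j]&=\frac1N\E\big[W_j\big(\beta a(\phi_\tau-\lambda_j)+a_\tau\big)\big]+O(N^{-2}),\\
b_jW_j-b_{j-1}W_{j-1}&=b_j(W_j-W_{j-1})+\frac1Nb_xW_{j-1}+O(N^{-2}).
\end{align*}
With $G_j=\E[W_j(\ell(\lambda_j)+b_j)]$, the outcome is
\begin{equation}\label{eq:key}
\frac d{dt}\E[W_{j-1}\sigma_j+aW_j]+G_j-G_{j-1}\le\frac1N\E F_j+\frac{C_\beta}{N^2}\E[1+|\sigma_j|],
\end{equation}
where
\begin{align*}
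F_j={}&N(W_j-W_{j-1})(I_j+b)+\beta W_{j-1}\big[(\phi_\tau-\lambda_{j-1})\sigma_j-\lambda_{j-1}\log\lambda_{j-1}\big]\\
&+W_j\big[\beta a(\phi_\tau-\lambda_j)+a_\tau\big]+b_xW_{j-1}.
\end{align*}

Sum (\ref{eq:key}) over $2\le j\le n+1$, integrate over $[0,n]$ and divide by $N$. Only the four sides of the
rectangle contribute on the left. By Lemma~\ref{lem:barrier}(ii) the weights there are at most $e^{-\beta\delta/2}$,
except with vanishing probability on the side $j=1$. In view of (\ref{eq:mass}),
\begin{equation}\label{eq:lower}
\liminf_{N\to\infty}\Eb F_j\ge-Ce^{-\beta\delta/2}.
\end{equation}

We next identify the limit of $F_j$. Put $W=e^{\beta(\phi-H)}$, $I=g(Q)\log\lambda-\lambda+1$ and
$\sigma=\log(\pi_\lambda(Q)/w(Q))$. We have $W_j/W_{j-1}=\exp(\beta(Q_j+\phi_x)/N+O(N^{-2}))$. Also
$\pi_\lambda(Q)>0$ almost surely, and in particular $\lambda>0$ whenever $Q>0$. So $F_j$ converges in distribution to
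\[
F=\beta W\big[(Q+\phi_x)(I+b)+(\phi_\tau-\lambda)(\sigma+a)-\lambda\log\lambda\big]+W(a_\tau+b_x).
\]

The positive parts of $F_j$ are uniformly integrable. Indeed, $N(W_j-W_{j-1})$ lies between $-C_\beta$ and
$C_\beta(1+Q_j)$, and $I_j+b\le\ell(g(Q_j))$ by (\ref{eq:means}). Hence
\[
F_j\le C_\beta\big[(1+Q_j)\,\ell(g(Q_j))+1+|I_j|+|\sigma_j|\big].
\]
Now $\ell(g(k))\to0$ and $\Eb Q_j\le C$, so Lemma~\ref{lem:moments} shows that the right side is uniformly integrable.
Fatou's lemma yields $\limsup\Eb F_j\le\Eb F$.

Under $\pi_\lambda$ the means of $g(Q)$ and $Qg(Q)$ are $\lambda$ and $\lambda(m(\lambda)+1)$. The means of $I$, $QI$
and $\sigma$ are therefore $\ell(\lambda)$, $m(\lambda)\ell(\lambda)+\lambda\log\lambda$ and $s(\lambda)$. By
Proposition~\ref{prop:local}, the conditional mean of the square bracket in $F$ given $(\tau,x,H,\lambda)$ is exactly
the left side of (\ref{eq:mult}). Thus $\Eb F\le(C-c\beta)\Eb W$. Together with (\ref{eq:lower}), this gives
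\[
(c\beta-C)\,\Eb e^{\beta(\phi-H)}\le Ce^{-\beta\delta/2}
\]
for every $\beta>0$. Letting $\beta\to\infty$, we find that $H\ge\phi(\tau,x)$ almost surely.

Letting $\delta\to0$ gives $H\ge h(\tau,x)$, and Lemma~\ref{lem:upper} then forces $H=h(\tau,x)$. This holds for
every subsequential limit, so $\Eb|D_j/N-h(\tau,x)|\to0$. As $T$ is arbitrary and $D_j(t)$ is monotone in both $j$
and $t$, we have convergence in probability at each continuity point of $h$.
\endproof

\medskip
The same limits determine the distribution of the queue lengths. The result is a time-dependent form of Jackson's
theorem.

\begin{theorem}\label{thm:product}
Assume (\ref{eq:convex}) and (\ref{eq:data}), and let $\lambda(\tau,x)=\partial_\tau h(\tau,x)$. Let $\mu^N_{\tau,x}$
be the joint law of the queue lengths at stations $\lceil Nx\rceil+1,\dots,\lceil Nx\rceil+r$ at time $N\tau$. Then,
for all $r$ and $T$,
\[
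\int_0^T\!\!\int_0^T\big\|\mu^N_{\tau,x}-\pi_{\lambda(\tau,x)}^{\otimes r}\big\|_{\rm TV}\,dx\,d\tau\longrightarrow0.
\]
\end{theorem}
\proof
Being monotone in each variable, $h$ is differentiable almost everywhere~\cite{chabrillac}. Let $q$ be an interior
point of differentiability. Let $q_0$ be a point on the axes at which the minimum in (\ref{eq:h}) is attained, and put
$v=q-q_0\ne0$. Then $h(q-\varepsilon v)\le h(q)-\varepsilon\Gamma(v)$ for $0<\varepsilon<1$. Combining this with
(\ref{eq:grad}), where now $\bar h=h$, we get for almost every $q$
\[
\Gamma(v)\le v\cdot\nabla h(q)\le\Eb\big[v_1\lambda-v_2m(\lambda)\,\big|\,(\tau,x)=q\big].
\]
So the random variable $\lambda$ almost surely maximizes $v_1\lambda-v_2m(\lambda)$ over $\Lambda$. The maximizer is
unique, because $m$ is strictly convex (Appendix~A). By (\ref{eq:grad}) it equals $\lambda(q)$.

Proposition~\ref{prop:local} and Scheff\'e's lemma now give $\Eb\|p_j-\pi_{\lambda(\tau,x)}\|_{\rm TV}\to0$. The same
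holds for $p_{j+i}$ with fixed $i$, since translations are continuous in $L^1$. By (\ref{eq:ci}), $p_{j+i}$ is the
conditional law of $Q_{j+i}$ given $\F_{j+i}$ and all later queues. Replacing the coordinates one at a time, starting
upstream, bounds the distance in the theorem by $\sum_{i<r}\E\|p_{j+i}-\pi_{\lambda(\tau,x)}\|_{\rm TV}$.
\endproof

\medskip
Where the density $-\partial_xh$ exceeds $\rho_c$, we have $\lambda(\tau,x)=1$. A typical queue there has the critical
law $\pi_1$, and the excess customers sit in a vanishing fraction of the stations.

\section{Relaxation times}\label{sec:relaxation}
We apply Theorem~\ref{thm:main} to a line of $N$ stations with Poisson arrivals of rate $\nu\in(0,1)$. In equilibrium
it holds about $Nm(\nu)$ customers.

\begin{corollary}
Assume (\ref{eq:convex}), and suppose that $M(x)=\rho x$ with $\rho\ne m(\nu)$. Define
\[
\tau_*=\begin{cases}
m'(\nu)&\text{if }\rho<m(\nu),\\[1mm]
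\dfrac{\rho-m(\nu)}{J(\rho)-\nu}&\text{if }\rho>m(\nu).
\end{cases}
\]
Then $N^{-1}\sum_{j\le N}Q_j(N\tau)\to m(\nu)$ in probability if and only if $\tau\ge\tau_*$.
\end{corollary}
\proof
By the minimax theorem, the two infima in (\ref{eq:h}) are
\[
\sup_{\lambda\in\Lambda}\big[\lambda\tau-\max\{\rho,m(\lambda)\}x\big]
\quad\text{and}\quad\max_{\lambda\le\nu}\,[\lambda\tau-m(\lambda)x].
\]
Using the convexity of $m$, we find that
\[
h(\tau,x)=\begin{cases}
\max_{J(\rho)\le\lambda\le\nu}[\lambda\tau-m(\lambda)x]&\text{if }\rho<m(\nu),\\
\min\{\nu\tau-m(\nu)x,\ J(\rho)\tau-\rho x\}&\text{if }\rho>m(\nu).
\end{cases}
\]
The normalized content of the line converges to $\nu\tau-h(\tau,1)$, which equals $m(\nu)$ precisely when
$\tau\ge\tau_*$.
\endproof

\medskip
The first case is a rarefaction wave and the second a shock. Behind either of them, Theorem~\ref{thm:product} gives
the stationary product law locally. For constant rates, an empty line needs time $(1-\nu)^{-2}$ per station. By
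comparison, the relaxation time of \cite{diekerwarren} is $(1-\sqrt\nu)^{-2}$ when the bottleneck has rate one,
whatever the number of stations. For $g(k)=1+\gamma/k$ with $\gamma>2$ one has $\rho_c=1/(\gamma-2)$, and a condensed
line with $\rho>\rho_c$ is cleared in time $N(\rho-m(\nu))/(1-\nu)$.

\section{Generalizations}\label{sec:general}
Since the input in Theorem~\ref{thm:main} is arbitrary, the theorem also applies to the zero-range process in its
usual settings. For bounded $\rho_0\ge0$ with antiderivative $-h_0$, the entropy solution of (\ref{eq:pde}) on $\R$ is
$\rho=-\partial_xh$, where $h$ is the viscosity solution
\begin{equation}\label{eq:line}
h(\tau,x)=\inf_{y\le x}\,[h_0(y)+\Gamma(\tau,x-y)]
\end{equation}
of $\partial_\tau h=J(-\partial_xh)$; see \cite{karlsenrisebro}.

\begin{corollary}
Assume (\ref{eq:convex}), and consider the totally asymmetric zero-range process with rates $g$ on $\Z$ or on
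$\Z/N\Z$. Suppose that $N^{-1}\sum_jQ_j(0)\delta_{j/N}$ converges vaguely in probability to $\rho_0(x)\,dx$, with
$\rho_0$ bounded. Then, for every $\tau>0$, $N^{-1}\sum_jQ_j(N\tau)\delta_{j/N}$ converges in the same sense to
$\rho(\tau,x)\,dx$, where $\rho$ is the entropy solution of (\ref{eq:pde}).
\end{corollary}
\proof
On $\Z$, regard the departures from site $0$ as the input to the sites $1,2,\dots$. This input is independent of their
marks and is dominated by a Poisson process of rate $g^*$. Condition on it. By Helly's theorem, (\ref{eq:data}) then
holds along subsequences.

Convexity gives $m(\lambda)\ge\lambda/g(1)$, so $\Gamma(\tau,x)=0$ for $x\ge g(1)\tau$. For such $x$, neither the
second infimum in (\ref{eq:h}) nor the points $y<0$ in (\ref{eq:line}) improve on the choice $y=0$. The two formulas
therefore agree there, whatever $A$ is. Since the origin can be placed arbitrarily far to the left, the claim follows.

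For the ring, use the same marks on an arc and on $\Z$, with periodically extended initial state. A discrepancy
advances by one site only at a mark, so it travels at speed at most $g^*+o(1)$. This proves the claim for
$\tau<1/(2g^*)$, and the Markov property extends it to all $\tau$.
\endproof

\medskip
A line made of finitely many segments, each of length proportional to $N$ and with its own rates, can be treated one
segment at a time. If $M$ is continuous, Theorem~\ref{thm:main} shows that the output of each segment is an admissible
input for the next. The limiting rate of the slowest segment then caps the throughput, as a bottleneck does in
\cite{diekerwarren}.

We have not treated networks with feedback, rates without a positive finite limit, or the speed of convergence in
Theorem~\ref{thm:main}. Hypothesis (\ref{eq:convex}) is not needed for Sections~\ref{sec:balance}
and~\ref{sec:local} or for Lemma~\ref{lem:upper}, but it is essential to our lower bound. For a flux with inflection
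points, one entropy inequality does not single out a weak solution, and we make no claim about the limit in that case.

\appendix
\section{The mean queue length}
The series $Z$ has radius of convergence one, so $m=\lambda Z'/Z$ is real analytic on $[0,1)$. We have
$m'(0)=1/g(1)$, and $\lambda m'(\lambda)$ is the variance of $\pi_\lambda$. Hence $m'>0$. If $m$ were affine on an
interval, it would be linear and $Z$ would be an exponential function, which is entire. Under (\ref{eq:convex}), $m$
is therefore strictly convex.

Suppose that $g(1)\ge g(2)\ge\cdots$. Then $w(0)=1$ and $w(k)^2\le w(k-1)w(k+1)$ for $k\ge1$. Kaluza's
theorem~\cite{kaluza} states that the power series $B=1-1/Z$ of such a sequence has nonnegative coefficients. The same
is then true of $m=\lambda B'Z$, so (\ref{eq:convex}) holds. Apart from constant rates, none of these networks is
attractive. Hypothesis (\ref{eq:convex}) also holds when $g$ is concave on $\Z_+$, as for multi-server
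stations~\cite{bks}.

{\small
\begin{thebibliography}{99}
\bibitem{bmrs} C. Bahadoran, T. Mountford, K. Ravishankar and E. Saada, \emph{Hydrodynamics in a condensation regime:
the disordered asymmetric zero-range process}, Ann. Probab. \textbf{48} (2020).
\bibitem{bks} M. Bal\'azs, J. Komj\'athy and T. Sepp\"al\"ainen, \emph{Microscopic concavity and fluctuation bounds in
a class of deposition processes}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{48} (2012).
\bibitem{bremaud} P. Br\'emaud, \emph{Point processes and queues}, Springer, 1981.
\bibitem{chabrillac} Y. Chabrillac and J.-P. Crouzeix, \emph{Continuity and differentiability properties of monotone
real functions of several real variables}, Math. Programming Stud. \textbf{30} (1987).
\bibitem{dow} C. De Lellis, F. Otto and M. Westdickenberg, \emph{Minimal entropy conditions for Burgers equation},
Quart. Appl. Math. \textbf{62} (2004).
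\bibitem{diekerwarren} A. B. Dieker and J. Warren, \emph{Series Jackson networks and non-crossing probabilities},
Math. Oper. Res. \textbf{35} (2010); arXiv:0808.0513.
\bibitem{evans} M. R. Evans, \emph{Phase transitions in one-dimensional nonequilibrium systems}, Braz. J. Phys.
\textbf{30} (2000).
\bibitem{fritz} J. Fritz, \emph{Entropy pairs and compensated compactness for weakly asymmetric systems}, Adv. Stud.
Pure Math. \textbf{39} (2004).
\bibitem{fritztoth} J. Fritz and B. T\'oth, \emph{Derivation of the Leroux system as the hydrodynamic limit of a
two-component lattice gas}, Comm. Math. Phys. \textbf{249} (2004).
\bibitem{glynnwhitt} P. W. Glynn and W. Whitt, \emph{Departures from many queues in series}, Ann. Appl. Probab.
\textbf{1} (1991).
\bibitem{gss} S. Grosskinsky, G. M. Sch\"utz and H. Spohn, \emph{Condensation in the zero range process: stationary
and dynamical properties}, J. Stat. Phys. \textbf{113} (2003).
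\bibitem{jackson} J. R. Jackson, \emph{Jobshop-like queueing systems}, Management Sci. \textbf{10} (1963).
\bibitem{kaluza} T. Kaluza, \emph{\"Uber die Koeffizienten reziproker Potenzreihen}, Math. Z. \textbf{28} (1928).
\bibitem{karlsenrisebro} K. H. Karlsen and N. H. Risebro, \emph{A note on front tracking and the equivalence between
viscosity solutions of Hamilton--Jacobi equations and entropy solutions of scalar conservation laws}, Nonlinear Anal.
\textbf{50} (2002).
\bibitem{panov} E. Yu. Panov, \emph{Uniqueness of the solution of the Cauchy problem for a first order quasilinear
equation with one admissible strictly convex entropy}, Math. Notes \textbf{55} (1994).
\bibitem{prabhakargallager} B. Prabhakar and R. Gallager, \emph{Entropy and the timing capacity of discrete queues},
IEEE Trans. Inform. Theory \textbf{49} (2003).
\bibitem{rezakhanlou} F. Rezakhanlou, \emph{Hydrodynamic limit for attractive particle systems on $\Z^d$}, Comm. Math.
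Phys. \textbf{140} (1991).
\bibitem{rost} H. Rost, \emph{Non-equilibrium behaviour of a many particle process: density profile and local
equilibria}, Z. Wahrsch. Verw. Gebiete \textbf{58} (1981).
\bibitem{schutzharris} G. M. Sch\"utz and R. J. Harris, \emph{Hydrodynamics of the zero-range process in the
condensation regime}, J. Stat. Phys. \textbf{127} (2007).
\bibitem{seppalainen} T. Sepp\"al\"ainen, \emph{Hydrodynamic scaling, convex duality and asymptotic shapes of growth
models}, Markov Process. Related Fields \textbf{4} (1998).
\bibitem{srinivasan} R. Srinivasan, \emph{Queues in series via interacting particle systems}, Math. Oper. Res.
\textbf{18} (1993).
\bibitem{varadhan} S. R. S. Varadhan, \emph{Large deviations for the asymmetric simple exclusion process}, Adv. Stud.
Pure Math. \textbf{39} (2004).
\bibitem{yau} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys.
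\textbf{22} (1991).
\end{thebibliography}}

\end{document}
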